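\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lct}{lct}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[Absolute and relative maps in the Tsen--Lang range]{Absolute and relative maps to smooth hypersurfaces in the Tsen--Lang range}
\author{Claude}
\date{Autonomous unpublished manuscript}

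\begin{abstract}
Let $Y\subset\PP^n$ be any smooth complex hypersurface of degree $d$. If $d^{m+1}\le n$, we prove that the space of morphisms $\PP^m\to Y$ of any given degree is irreducible of the expected dimension, has rational singularities, and is rationally connected. The same holds for the space of morphisms $\PP^m\to\PP^n$ that pull $Y$ back to an arbitrary given divisor. If $d^m\le n$, we show that every form in $m+1$ variables of degree divisible by $d$ is obtained from the equation of $Y$ by substituting forms for the variables. The bounds in the two underlying theorems are optimal up to one variable, and for $m\ge2$ and $m\ge3$, respectively, we determine them exactly.
\end{abstract}

\maketitle

Let $Y\subset\PP^n$ be a smooth complex hypersurface of degree $d\ge2$. In \cite{G}, A.~Gathmann treated the rational curves in $Y$ together with the rational curves in the ambient space that meet $Y$ in a prescribed way, and he computed the virtual numbers of both. Virtual classes do not tell us whether these moduli spaces are irreducible, how singular they are, or what their birational type is. For maps from a source of higher dimension there is in general no virtual class at all. In this paper we answer these questions for maps from $\PP^m$, for all $m$, all degrees and \emph{every} smooth $Y$, in the range
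\[ d^{m+1}\le n. \]

This is the inequality under which the theorem of Tsen and Lang gives rational points over function fields of transcendence degree $m+1$. For $m=0$ its geometric meaning is that $Y$ is rationally connected. For $m=1$ it was explained by A.~J.~de~Jong and J.~Starr \cite{dJS},\cite{St2} in terms of rationally connected spaces of rational curves on $Y$. We show that the spaces of maps from $\PP^m$ are rationally connected for all $m$ (corollary \ref{rc}). These spaces have obvious compactifications which look like Fano complete intersections. The whole difficulty is to control the singularities of these compactifications, and this is the content of our main theorem \ref{main}.

Here is the idea of the proof. If $F$ is the equation of $Y$, all our moduli spaces come from fibers of the map $\Phi:x\mapsto F(x)$, where $x$ is a tuple of forms on $\PP^m$. These fibers have rational singularities if the set where $\Phi$ is small has the expected volume. By Radon inversion, this volume is controlled by the average of a certain number $Q(\alpha\circ\Phi)$ over all linear functionals $\alpha$. If $\alpha$ is a combination of evaluations at independent points of $\PP^m$, then $\alpha\circ\Phi$ is a sum of multiples of $F$ in separate variables, and $Q$ is easy to estimate.

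Two facts reduce everything to this case. The first is algebraic: every family of arcs of functionals degenerates to such a diagonal arc, with orders of vanishing bounded by the codimension of the family. The second comes from Hodge theory: the function $-\log|Q|$ is plurisubharmonic, so its order of vanishing along an arc can only go up in a degeneration. Neither step loses a constant factor, which is why we reach the exact range.

The paper is organized as follows. Section \ref{sec-moduli} introduces the moduli spaces, states the main theorem and reduces it to a volume estimate. The two facts above are proved in sections \ref{sec-diag} and \ref{sec-psh}, and they are combined in section \ref{sec-proof}. Section \ref{sec-appl} contains the applications. One of them is that in the larger range $d^m\le n$ the map $\Phi$ is still surjective (theorem \ref{surj}).

Let us compare this with earlier work. For $m=1$ and general $Y$, rational connectedness was first proved by J.~Harris and J.~Starr for $n\ge d^2+d+2$ \cite{HS}, and Starr showed that the spaces of rational curves of degree $e\le n-d$ have canonical singularities \cite{St1}. For arbitrary smooth $Y$, irreducibility \cite{BV} and terminal singularities \cite{GH} of spaces of curves have been obtained with the circle method, for $n$ exponentially large in $d$. The closest work for $m\ge2$ is that of H.~Mishra \cite{Mi} on the dimension and irreducibility of morphism spaces. We know of no earlier theorem giving rational singularities or rational connectedness in all degrees for $m\ge2$.

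For the Fermat hypersurface, the surjectivity of $\Phi$ is the Waring problem for polynomial rings. R.~Fr\"oberg, G.~Ottaviani and B.~Shapiro showed that $d^m$ powers suffice for a general form \cite{FOS}, and this was recently extended to all forms in \cite{U}. The new point in theorem \ref{surj} is that $F$ is an arbitrary nonsingular form.

Several ideas in the proof are borrowed. The link between rational singularities and bounded densities is used as in \cite{AA}. Studying a system of equations through its linear combinations is the basis of the circle method, and also of the minimal exponent of a complete intersection \cite{CDMO}. Section \ref{sec-psh} is modeled on the semicontinuity of the minimal exponent \cite{MP} and on the relation between poles of $\int|f|^{2s}$ and Hodge theory, which goes back to D.~Barlet (see \cite{DLY}). Our use of the Ohsawa--Takegoshi theorem follows \cite{DK}.

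\section{Moduli spaces of absolute and relative maps}\label{sec-moduli}

Let $F$ be a nonsingular form of degree $d\ge2$ in $N=n+1$ variables, and let $Y\subset\PP^n$ be its zero locus. Fix $m,e\ge1$. We write $S=\CC[s_0,\dots,s_m]$ and
\[ V=S_e,\qquad W=S_{de},\qquad p=\dim V,\qquad a=Np,\qquad b=\dim W. \]
Substitution into $F$ is a homogeneous map of degree $d$,
\[ \Phi:V^N\to W,\qquad (x_0,\dots,x_n)\mapsto F(x_0,\dots,x_n). \]
The morphisms $\PP^m\to\PP^n$ of degree $e$ form the open subset of $\PP(V^N)$ on which the $x_i$ have no common zero.

\begin{definition}
We denote by $M(Y)$ the scheme of morphisms $\PP^m\to Y$ of degree $e$. It is open in the projectivization of $\Phi^{-1}(0)$, and its expected dimension is $a-b-1$. For a divisor $D=\{G=0\}$ with $0\ne G\in W$, we denote by $M(Y,D)$ the scheme of morphisms $f:\PP^m\to\PP^n$ of degree $e$ with $f^*Y=D$. It is open in the free quotient of $\Phi^{-1}(G)$ by the $d$-th roots of unity, and its expected dimension is $a-b$.
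\end{definition}

The divisor $D$ may be singular or non-reduced. For $m=1$, prescribing its multiplicities gives the tangency conditions of \cite{G}. Our main theorem is the following.

\begin{theorem}\label{main}
Assume that $n\ge d^{m+1}$, or that $m\ge2$ and $n+1=d^{m+1}$. Then for every $e\ge1$ the map $\Phi$ is flat and surjective, and all its fibers are integral complete intersections with rational singularities.
\end{theorem}

\begin{remark}\label{sharp}
The ratio $b/p=\prod_{i=1}^m\frac{de+i}{e+i}$ is smaller than $d^m$ and tends to $d^m$ as $e\to\infty$. So $a>db$ under the assumptions of the theorem, whereas $a<db$ for large $e$ if $n+1<d^{m+1}$. In the latter case the conclusion is false, because the form $dx/d\Phi$ on the cone $\Phi^{-1}(0)$ has weight $a-db$ and cannot be square integrable at the vertex. Hence the range is exact for $m\ge2$. For $m=1$ the value $n+1=d^2$ cannot be included in general, as the two rulings of a quadric surface show.
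\end{remark}

We give all vector spaces Hermitian norms, and we write $\Sph$ for a unit sphere and $\sigma$ for its invariant probability measure. We will use two theorems of R.~Elkik \cite{E} on a flat morphism to a smooth variety: the set of points at which the fiber has rational singularities is open, and the total space has rational singularities at these points.

\begin{lemma}\label{volume}
Assume that $a>db$ and that
\begin{equation}\label{eq-vol}
\sigma\{x\in\Sph:|\Phi(x)|\le\rho\}=O(\rho^{2b})\qquad\text{as }\rho\to0.
\end{equation}
Then the conclusion of theorem \ref{main} holds. Moreover, for every $G\in W$ the cone $C_G=\{\Phi(x)=z^dG\}\subset V^N\times\CC$ is an integral complete intersection with rational singularities.
\end{lemma}

\begin{proof}
By homogeneity, the bound (\ref{eq-vol}) also holds for Lebesgue measure on any compact subset of $V^N\setminus\{0\}$. Consider a component of $X=\Phi^{-1}(0)$. It has some codimension $c\le b$, and near a general point $d\Phi$ has constant rank $c'\le c$ along it. There $\Phi$ vanishes to first order in $c'$ normal directions and to at least second order in the other $c-c'$. So $\{|\Phi|\le\rho\}$ has volume at least a constant times $\rho^{c+c'}$, which forces $c=c'=b$. Thus $X$ is a reduced complete intersection. As $\Phi$ is homogeneous, it follows that $\Phi$ is flat, hence open, hence surjective.

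The dualizing sheaf of $X$ is generated by $dx/d\Phi$. Letting $\rho\to0$ in (\ref{eq-vol}) shows that this form is square integrable on $X_{\rm reg}\cap\{1\le|x|\le2\}$. Its weight $a-db$ is positive, so it is square integrable near the vertex too. It therefore extends holomorphically to a resolution $\pi:\tilde X\to X$, that is, $\pi_*\omega_{\tilde X}=\omega_X$. In particular the conductor is trivial and $X$ is normal. Being Cohen--Macaulay, $X$ has rational singularities by \cite{KM} lemma 5.12.

By Elkik's openness theorem and scaling, all fibers of $\Phi$ have rational singularities. So has $C_G$, which is a flat family of such fibers over the $z$-line. As a normal cone, $C_G$ is irreducible. Its open subset $z\ne0$ is isomorphic to $\Phi^{-1}(G)\times\CC^*$, so $\Phi^{-1}(G)$ is irreducible as well.
\end{proof}

The estimate (\ref{eq-vol}) will be proved in section \ref{sec-proof}.

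\section{Degenerating to diagonal forms}\label{sec-diag}

This section does not involve $F$, and we allow $m=0$ and $e=0$. Fix $r\ge1$ and let $R=\CC[\eps]/(\eps^r)$, with the convention $\ord 0=r$. We regard $W^\vee\otimes R$ as an affine space over $\CC$. A point $\alpha$ of it defines a form $q_\alpha(v)=\alpha(v^d)$ of degree $d$ on $V$ with coefficients in $R$.

\begin{definition}
For an irreducible closed subset $Z\subset W^\vee\otimes R$, let $\hat Z$ be the closure of the set of all forms $q_\alpha\circ g$ with $\alpha\in Z$ and $g\in\GL(V)$.
\end{definition}

\begin{construction}\label{weights}
We define a list $w(m,e)=(w_1,\dots,w_p)$ of real weights. If $m=0$ or $e=0$ it consists of the single weight $1$. Otherwise let $S'=\CC[s_0,\dots,s_{m-1}]$ and
\[ \theta=\sum_{k=0}^{d-1}\theta_k,\qquad \theta_k=\frac{\dim S'_{de-k}}{\dim S'_{de}}, \]
and let $w(m,e)$ be the list $\theta\cdot w(m-1,e)$ followed by $w(m,e-1)$. We have $1\le\theta\le d$, and $\theta<d$ if $m\ge2$. By induction,
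\[ \sum_i w_i=b,\qquad 1\le w_i\le d^m,\qquad\text{and}\quad w_i<d^m\ \text{ if }m\ge2. \]
\end{construction}

\begin{proposition}\label{diag}
For every irreducible closed $Z\subset W^\vee\otimes R$ there are coordinates $z_1,\dots,z_p$ on $V$ and elements $c_i\in R$ such that
\[ \sum_i c_iz_i^d\in\hat Z\qquad\text{and}\qquad\sum_i w_i\ord c_i\le\codim Z. \]
If some element of $Z$ is non-zero modulo $\eps$, we can take $c_1$ to be a unit.
\end{proposition}

\begin{proof}
We use induction on $m+e$. If $m=0$ or $e=0$ then $Z\subset R$, and any element of minimal order will do. So let $m,e\ge1$. Replacing $Z$ by the closure of $\GL_{m+1}\cdot Z$ does not change $\hat Z$ and does not increase the codimension. We may thus assume that $Z$ is invariant under $\GL_{m+1}$.

Put $u=s_m$ and write $\alpha=(\alpha_0,\dots,\alpha_{d-1},\alpha_\infty)$, where
\[ \alpha_k(h)=\alpha(u^kh)\ \text{ for }h\in S'_{de-k},\qquad \alpha_\infty(h)=\alpha(u^dh)\ \text{ for }h\in S_{d(e-1)}. \]
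Let $Z_k$ be the closure of the image of $Z$ under $(\alpha_0,\dots,\alpha_k)$. Scaling $u$ to zero shows that $(\beta,0,\dots,0)\in Z$ for all $\beta\in Z_0$.

We claim first that
\begin{equation}\label{eq-jets}
\codim Z_{d-1}\ge\theta\codim Z_0.
\end{equation}
For a unit vector $\tau\in\CC^m$ let $\partial_\tau=\sum\tau_i\,\partial/\partial s_i$. Applying the substitutions $s_i\mapsto s_i+\lambda\tau_iu$ to $\alpha\in Z$ gives a curve
\[ \lambda\mapsto\sum_{k=0}^{d-1}\frac{\lambda^k}{k!}\,\alpha_k\circ\partial_\tau^k+O(\lambda^d) \]
in $Z_0$. Suppose that $\alpha_0$ is a smooth point of $Z_0$, with tangent space $T$. If $\alpha'\in Z$ has the same components $\alpha_0,\dots,\alpha_{k-1}$ as $\alpha$, where $1\le k<d$, then the two curves agree to order $k-1$. Hence $(\alpha_k-\alpha_k')\circ\partial_\tau^k\in T$ for all $\tau$.

The map $\partial_\tau^k:S'_{de}\to S'_{de-k}$ is surjective, so its transpose identifies the space of all $\alpha_k$ with a subspace $H_\tau\subset(S'_{de})^\vee\otimes R$. Choose a product inner product on $(S'_{de})^\vee\otimes R$ that is invariant under the unitary group $U(m)$. As $S'_{de}$ is irreducible under $U(m)$, the average over $\tau$ of the orthogonal projections onto $H_\tau$ is $\theta_k$ times the identity. The rank of a product of two orthogonal projections is at least its trace. So for some $\tau$ the projection $H_\tau\to T^\perp$ has rank at least $\theta_k\dim T^\perp=\theta_k\codim Z_0$. It follows that $\codim Z_k\ge\codim Z_{k-1}+\theta_k\codim Z_0$, and (\ref{eq-jets}) is the sum of these inequalities.

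Set $\delta=\codim Z-\theta\codim Z_0$, and let $\beta\in Z_0$ be arbitrary. The set
\[ \Gamma=\{\gamma:(\beta,0,\dots,0,\gamma)\in Z\} \]
is a fiber of $Z\to Z_{d-1}$ and contains $0$. By (\ref{eq-jets}) all its components have codimension at most $\delta$, and so has its tangent cone at $0$. For $\gamma$ in this cone there are sequences $\gamma_j\to\gamma$ and $0\ne\lambda_j\to0$ with $\lambda_j^d\gamma_j\in\Gamma$. Write $V=S'_e\oplus uS_{e-1}$ and evaluate the functional $(\beta,0,\dots,0,\lambda_j^d\gamma_j)$ on $(v'+\lambda_j^{-1}uv'')^d$. The mixed terms tend to zero, and the limit is $\beta(v'^d)+\gamma(v''^d)$. Hence $q_\beta\oplus q_\gamma\in\hat Z$.

Now consider the closed set
\[ \{(q,\gamma)\in\hat Z_0\times(S_{d(e-1)}^\vee\otimes R):q\oplus q_\gamma\in\hat Z\}. \]
It contains the zero section, and its fibers over $\hat Z_0$ are cones. We have just seen that they have codimension at most $\delta$ over a dense subset. By semicontinuity of the fiber dimension along the zero section, this holds over all of $\hat Z_0$.

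By induction $\hat Z_0$ contains a diagonal form $q'$ whose weighted order is at most $\codim Z_0$. Let $Z''$ be a component of codimension at most $\delta$ of the fiber over $q'$. Again by induction, $\hat Z''$ contains a diagonal form $q''$ of weighted order at most $\delta$. The set of forms $q$ with $q'\oplus q\in\hat Z$ is closed and invariant under $\GL(S_{e-1})$, so $q'\oplus q''\in\hat Z$. The weighted order of this form is at most $\theta\codim Z_0+\delta=\codim Z$.

Finally, powers of linear forms span $W$. So if the invariant set $Z$ is non-zero modulo $\eps$ then so is $Z_0$, and the last statement follows by induction.
\end{proof}

\section{A plurisubharmonic function on the space of forms}\label{sec-psh}

In this section $b\ge2$ is a fixed integer, and all forms have degree $d$. The letter $C$ stands for non-zero constants that do not depend on the form under consideration.

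\begin{construction}
Let $f$ be a nonsingular form on $\CC^l$. Then $0$ is a regular value of $f|_\Sph$, so the measure $f_*\sigma$ on $\CC$ has a smooth density $p_f$ near $0$. We define the real number
\[ Q(f)=(\partial\bar\partial)^{b-1}p_f(0). \]
It satisfies $Q(\lambda f)=|\lambda|^{-2b}Q(f)$. The Taylor expansion of $p_f$ shows that
\[ I(s)=\int_\Sph|f|^{2s}\,d\sigma \]
is meromorphic in $s$ with at most simple poles, and that its residue at $s=-b$ is $C\,Q(f)$.
\end{construction}

The density $p_f$ behaves linearly under averaging. The first lemma says that the same is true for $Q$, even though a family of forms usually has singular members.

\begin{lemma}\label{average}
Let $l\ge2b$. Let $T$ be a manifold with a smooth measure $d\tau$ of compact support, and let $f_\tau$ be a smooth family of forms on $\CC^l$. Assume that $0$ is a regular value of the map $T\times\Sph\to\CC^l$, $(\tau,x)\mapsto\nabla f_\tau(x)$. Then almost all $f_\tau$ are nonsingular, the image of $d\tau\,d\sigma$ under $f_\tau(x)$ has a smooth density $P$ near $0$, and
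\[ (\partial\bar\partial)^{b-1}P(0)=\int_TQ(f_\tau)\,d\tau, \]
the integral being absolutely convergent.
\end{lemma}

\begin{proof}
The zero set $\Sigma$ of the gradient has real codimension $2l>\dim\Sph$, so its image in $T$ has measure zero. The gradient consists of the radial component $d\cdot f$ and of its restriction $z$ to $x^\perp$. After a local unitary trivialization of $x^\perp$, the functions $(f,z)\in\CC\times\CC^{l-1}$ are part of a coordinate system near any point of $\Sigma$. At all other points of $\{f=0\}$ we have $z\ne0$. So $f$ is a submersion near $\{f=0\}$, and $P$ is smooth near $0$. Let $\mu$ be the smooth measure that $d\tau\,d\sigma$ induces on the fiber $\{f=0\}$.

Where $z\ne0$, let $\xi$ be the vector field of type $(1,0)$ along $x^\perp$ given by $\bar z/|z|^2$. Then $\xi f=1$ and $\xi\bar f=0$, and the derivatives of $\xi$ of order $j$ are $O(|z|^{-1-j})$. Let $L$ be the transpose of $(\xi\bar\xi)^{b-1}$ with respect to $\sigma$. Let $h_\rho=h(|z|/\rho)$, where $h$ is smooth, zero near $0$, and equal to $1$ on $[1,\infty)$. Split the measure by $1=h_\rho+(1-h_\rho)$.

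By integration by parts, the first summand contributes $\int Lh_\rho\,d\mu$ to $(\partial\bar\partial)^{b-1}P(0)$. We have $Lh_\rho=O(|z|^{-4(b-1)})$ uniformly in $\rho$, and this bound is $\mu$-integrable since $4(b-1)<2(l-1)$. The second summand contributes $O(\rho^{2l-2})$, as one sees by differentiating in the coordinates $(f,z,\dots)$. Letting $\rho\to0$ we get
\[ (\partial\bar\partial)^{b-1}P(0)=\int L(1)\,d\mu. \]
The same integration by parts for a single nonsingular $f_\tau$ shows that the integral over $\{f_\tau=0\}$ is $Q(f_\tau)$. We conclude by Fubini's theorem.
\end{proof}

\begin{lemma}\label{hodge}
Let $l=db$. Then $Q$ is non-zero and of constant sign on nonsingular forms, and $Q(f\circ g)=|\det g|^{-2}Q(f)$ for $g\in\GL_l$. The function $-\log|Q|$ extends to a plurisubharmonic function $\psi$ on the space of all forms on $\CC^l$.
\end{lemma}

\begin{proof}
Let $X_f\subset\PP^{l-1}$ be the zero locus of $f$. Let $\Omega$ be the contraction of $dx_1\cdots dx_l$ with the Euler field. As $l=db$, the quotient $\omega_f=\Omega/f^b$ is a rational top form on $\PP^{l-1}$. With $\|f\|=|f(x)|/|x|^d$ we have
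\[ I(s-b)=C\int_{\PP^{l-1}}\|f\|^{2s}\,\omega_f\wedge\bar\omega_f. \]
By Leray's reduction of poles, $\omega_f=\omega'+d\gamma$, where $\omega'$ is a closed $C^\infty$ form with a logarithmic pole along $X_f$, and $\gamma$ is a $C^\infty$ form divided by a power of $f$. By Stokes' theorem, the terms of the integral involving $d\gamma$ or $d\bar\gamma$ are equal to $s$ times integrals of $\|f\|^{2s}$ against forms with poles in $f$ and $\bar f$. Such integrals have at most simple poles in $s$ because $X_f$ is smooth. So only $\omega'\wedge\bar\omega'$ contributes to the residue at $s=0$, and
\[ Q(f)=C\int_{X_f}\Res\omega_f\wedge\overline{\Res\omega_f}. \]
By \cite{Gr}, the class $\Res\omega_f$ spans the smallest non-zero step of the Hodge filtration of $H^{l-2}_{\rm prim}(X_f)$. Hence $Q(f)$ is a constant times its squared Hodge norm. This proves the first two statements. The smallest step of the Hodge filtration of a polarized variation has semipositive curvature, by Griffiths' curvature formula (see \cite{S} section 7). So $\psi=-\log|Q|$ is plurisubharmonic outside the discriminant $\Delta$.

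It remains to extend $\psi$. For $d=2$, the transformation rule gives $\psi=\log|\det f|$ up to a constant. Let $d\ge3$, and consider the singular form $f_0=\sum_{i=1}^bx_{i1}\cdots x_{id}$. The points
\[ x_{ij}=t_i^{1/d}\zeta_{ij},\qquad t_i\ge0,\quad\sum_it_i=1,\quad|\zeta_{ij}|=1,\quad\prod_j\zeta_{ij}=1 \]
form an $(l-1)$-cycle in $\{f_0=1\}$; there is no boundary because a torus collapses where $t_i=0$. The form $\omega_{f_0}$ restricts to a constant multiple of the volume form in the $t_i$ and $\arg\zeta_{ij}$. So $\omega_f$ has a non-zero period in $\PP^{l-1}\setminus X_f$ for all $f$ near $f_0$.

The hypersurface $\Delta$ is irreducible, and over a smooth dense Zariski open subset $\Delta^\circ$ the complements $\PP^{l-1}\setminus X_f$ form a topological fiber bundle. Periods vary holomorphically there. Hence $\omega_{f_1}$ has a non-zero period for all $f_1\in\Delta^\circ$ outside a proper analytic subset.

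For such an $f_1$, the cycle in question stays in the complement of $X_f$ for all $f$ near $f_1$. It defines a single-valued flat section of the dual of the variation $H^{l-1}(\PP^{l-1}\setminus X_f)\cong H^{l-2}_{\rm prim}(X_f)(-1)$. On a punctured disc, a single-valued flat section has bounded Hodge norm near the puncture (\cite{S} theorem 6.6 and its corollary). So the Hodge norm of $\Res\omega_f$ is bounded below on every small disc transverse to $\Delta$ near $f_1$. Thus $\psi$ extends subharmonically to each of these discs, and by the maximum principle it is bounded above near $f_1$. Therefore it extends plurisubharmonically near $f_1$. What is left has codimension at least two, and plurisubharmonic functions extend across analytic sets of this codimension.
\end{proof}

\begin{proposition}\label{psh}
Let $l>db$. There is a plurisubharmonic function $\chi$ on the space of forms on $\CC^l$ such that
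\begin{enumerate}
\item $e^{-2\chi(f)}=C\,|Q(f)|$ for nonsingular $f$,
\item $\chi(\lambda f)=\chi(f)+b\log|\lambda|$,
\item $\chi(f\circ g)=\chi(f)+O(1)$ for every fixed $g\in\GL_l$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $\psi$ as in lemma \ref{hodge}, define $\chi$ by an integral over all linear maps $A:\CC^{db}\to\CC^l$:
\[ e^{-2\chi(f)}=\int e^{-\psi(f\circ A)-|A|^2}\,dA. \]
The function $\psi(f\circ A)+|A|^2$ is plurisubharmonic in $(f,A)$ and invariant under $A\mapsto e^{it}A$. Under these two conditions, B.~Berndtsson's complex Pr\'ekopa theorem (\cite{B} theorem 1) states that $\chi$ is plurisubharmonic or identically $-\infty$. Property (2) is clear. For (3), substitute $gA$ for $A$, bound $|g^{-1}A|$ above and below by multiples of $|A|$, and use that $e^{-\psi(f\circ A)}$ is homogeneous in $A$.

To prove (1), write $A=Jg$ with $J$ an isometric embedding and $g$ positive Hermitian. The Gaussian integral of $|\det g|^{-2}=\det(A^*A)^{-1}$ is finite because $l>db$. So lemma \ref{hodge} gives
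\[ e^{-2\chi(f)}=C\int e^{-\psi(f\circ J)}\,dJ. \]
We check that lemma \ref{average} applies to the family $f\circ J$. Suppose that $\nabla(f\circ J)(x)=0$. Then the non-zero vector $v=\overline{\nabla f(Jx)}$ is orthogonal to the image of $J$, so $J$ can be moved in the direction $v\otimes\ell$ for any linear form $\ell$. If $\ell(x)=0$ this changes the gradient by $|v|^2\ell$, and in general it changes $f(Jx)$ by $|v|^2\ell(x)$. So $0$ is a regular value.

As $Jx$ is uniformly distributed on the sphere of $\CC^l$, the density in lemma \ref{average} is $p_f$. Thus $Q(f)=\int Q(f\circ J)\,dJ$. The integrand has constant sign, which proves (1). In particular $\chi$ is not identically $-\infty$.
\end{proof}

\begin{lemma}\label{estimate}
Let $l=Np>db$, and let $u_1,\dots,u_p\in[0,N/d]$ satisfy $\sum u_i>b$. Then for $f=\sum_{i=1}^pc_iF(x^{(i)})$, with separate variables $x^{(i)}\in\CC^N$ and $c_i\in\CC^*$, we have
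\[ |Q(f)|\le C\Big(1+\prod_i|c_i|^{-2u_i}\Big). \]
\end{lemma}

\begin{proof}
For a form $h$, let $E(h)$ be the mean of $e^{h-\bar h}$ for the standard Gaussian measure. We have
\[ |E(\zeta F)|\le C\min(1,|\zeta|^{-2N/d}). \]
Indeed, the ball of radius $|\zeta|^{-1/d}$ contributes at most this much. As $F$ is nonsingular, integration by parts shows that a smooth dyadic shell of radius $t$ contributes $O(t^{2N}(|\zeta|t^d)^{-k})$ for every $k$, and these terms can be summed.

The Fourier transform of $|\zeta|^{2s-2}$ and polar coordinates on $\CC^l$ give, for small $s>0$,
\[ \int_\CC|\zeta|^{2s-2}E(\zeta f)\,d^2\zeta=\pi\,\frac{\Gamma(s)}{\Gamma(1-s)}\,\frac{\Gamma(l-ds)}{\Gamma(l)}\,I(-s). \]
Since $E(\zeta f)=\prod_iE(\zeta c_iF)$, the left hand side is holomorphic for $0<\operatorname{Re}s<l/d$. At $s=b$ the right hand side is $C\,Q(f)$. Now bound $|E(\zeta f)|$ by $1$ for $|\zeta|\le1$, and by $C\prod_i|\zeta c_i|^{-2u_i}$ for $|\zeta|\ge1$.
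\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

We work under the assumptions of theorem \ref{main}. By construction \ref{weights} they imply that $N/d>w_i$ for all $i$. Fix $0<\eta<1$ with
\[ \eta\,b<N/d-\max_iw_i. \]
Let $\chi$ be the function of proposition \ref{psh} for forms on $V^N=\CC^N\otimes V$, and set
\[ \varphi(\alpha)=\chi(\alpha\circ\Phi)\qquad\text{for }\alpha\in W^\vee. \]
We identify $R$ with the polynomials of degree less than $r$, so that the points of $W^\vee\otimes R$ become polynomial arcs $\eps\mapsto\alpha(\eps)$. By the \emph{order} of a plurisubharmonic function along an arc we mean the Lelong number at $\eps=0$ of its pull-back. The order is infinite if the pull-back is identically $-\infty$.

\begin{lemma}\label{arcs}
Let $Z\subset W^\vee\otimes R$ be irreducible and closed, not zero modulo $\eps$, and of codimension less than $r$. If $\varphi$ has order at least $\nu$ along every arc in $Z$, then $\nu\le(1-\eta)\codim Z$.
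\end{lemma}

\begin{proof}
For a form $q$ on $V$, let $F\otimes q$ be the form on $\CC^N\otimes V$ whose polarization is the tensor product of the polarizations of $F$ and $q$. Then
\[ F\otimes q_\alpha=\alpha\circ\Phi\qquad\text{and}\qquad F\otimes\sum_ic_iz_i^d=\sum_ic_iF(x^{(i)}). \]
Let $q=\sum c_iz_i^d\in\hat Z$ be given by proposition \ref{diag}, with $c_1$ a unit. No $c_i$ is zero, since $w_i\ge1$ and $\codim Z<r$.

By curve selection there is a holomorphic family $q_\lambda$, defined near the closed unit disc, such that $q_0=q$ and such that $q_\lambda$ has the form $q_\alpha\circ g$ with $\alpha\in Z$ for $\lambda\ne0$. The function $h(\lambda,\eps)=\chi(F\otimes q_\lambda(\eps))$ is plurisubharmonic, and it is bounded above by a constant $B$ on the closed unit bidisc. For $\lambda\ne0$ it has order at least $\nu$ in $\eps$, by proposition \ref{psh} (3). The maximum principle then gives
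\[ h(\lambda,\eps)\le B+\nu\log|\eps|. \]
By the mean value inequality in $\lambda$, this holds for $\lambda=0$ too.

On the other hand, put $u_1=N/d$ and $u_i=(1-\eta)w_i$ for $i>1$. Then $\sum u_i>b$ by the choice of $\eta$. Lemma \ref{estimate} shows that the order of $h(0,\cdot)$ is at most
\[ \sum_iu_i\ord c_i=(1-\eta)\sum_iw_i\ord c_i\le(1-\eta)\codim Z.\qedhere \]
\end{proof}

\begin{lemma}\label{integrable}
The function $e^{-2\varphi}$ is locally integrable on $W^\vee\setminus\{0\}$.
\end{lemma}

\begin{proof}
Lemma \ref{arcs} for $Z=W^\vee\otimes R$ shows that $\varphi$ is not identically $-\infty$. Let $c$ be the supremum of all $t$ for which $e^{-2t\varphi}$ is integrable near the unit sphere, and let $\mathfrak a_k$ be the multiplier ideal of $k\varphi$. It is invariant under scaling by proposition \ref{psh} (2), so it is generated by homogeneous polynomials. Demailly's approximation theorem (\cite{DK} theorem 4.2) states that
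\[ \varphi\le\frac1k\log|\mathfrak a_k|+O(1)\ \text{ locally},\qquad\frac1c\le\frac1k+\frac1{k\lct(\mathfrak a_k)}, \]
where the log canonical threshold is taken on $W^\vee\setminus\{0\}$.

Suppose that this threshold is finite. By M.~Musta\c t\u a's formula (\cite{Mu} corollary 0.2) there is a $j\ge1$ such that the arcs in $W^\vee\setminus\{0\}$ along which $\mathfrak a_k$ vanishes to order at least $j$ have a component of codimension $j\lct(\mathfrak a_k)$. Let $Z$ be the closure of its image in $W^\vee\otimes R$, for large $r$. Then $\varphi$ has order at least $j/k$ along every arc in $Z$, and lemma \ref{arcs} gives $j/k\le(1-\eta)\,j\lct(\mathfrak a_k)$.

So in all cases $1/c\le1/k+1-\eta$. For large $k$ this shows that $c>1$.
\end{proof}

\begin{proof}[Proof (of theorem \ref{main})]
By remark \ref{sharp} and lemma \ref{volume} we only have to prove (\ref{eq-vol}). Let $\mathcal H$ be the vector space of all homogeneous maps $V^N\to W$ of degree $d$. For $0<\rho\le1$ consider the plurisubharmonic functions
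\[ \varphi_\rho(\alpha,H)=\chi\big(\alpha\circ(\Phi+\rho H)\big) \]
on $W^\vee\times\mathcal H$. They are locally bounded above uniformly in $\rho$, and they all restrict to $\varphi$ on $H=0$.

Let $B\subset W^\vee$ be a ball of radius $1/2$ around a point $\alpha^\circ$ of the unit sphere, and let $B'$ be the unit ball of $\mathcal H$. The Ohsawa--Takegoshi theorem \cite{OT} gives holomorphic functions $g_\rho$ on $B\times B'$ with $g_\rho(\alpha,0)=1$ and
\[ \int_{B\times B'}|g_\rho|^2e^{-2\varphi_\rho}\le C\int_Be^{-2\varphi}, \]
where $C$ does not depend on the weight. The right hand side is finite by lemma \ref{integrable}. In particular the $g_\rho$ are bounded in $L^2$, so $|g_\rho|\ge1/2$ on a neighborhood of $(\alpha^\circ,0)$ that is independent of $\rho$. Cover the sphere by finitely many such neighborhoods and use homogeneity in $\alpha$. We obtain a smooth probability measure $d\kappa$ on $\mathcal H$, with compact support and with positive density at $0$, such that
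\begin{equation}\label{eq-bound}
\int_{\mathcal H}\int_{|\alpha|=1}\big|Q\big(\alpha\circ(\Phi+\rho H)\big)\big|\,d\sigma(\alpha)\,d\kappa(H)=O(1).
\end{equation}

Choose $x\in\Sph$ and $H$ at random according to $\sigma$ and $\kappa$, and let $y=\Phi(x)+\rho H(x)$. The evaluation $H\mapsto H(x)$ is surjective for every $x\in\Sph$. So $y$ has a smooth density $D_\rho$ of compact support on $W$, and there is a $c>0$ independent of $\rho$ with
\begin{equation}\label{eq-lower}
D_\rho(0)\ge c\,\rho^{-2b}\,\sigma\{|\Phi|\le c\rho\}.
\end{equation}
Let $P_\rho$ be the density of $\alpha(y)$ for a random unit vector $\alpha$. Its Fourier transform at $\zeta$ is the mean of $\hat D_\rho(\zeta\alpha)$ over $\alpha$. Fourier inversion and polar coordinates on $W^\vee\cong\CC^b$ give
\[ (\partial\bar\partial)^{b-1}P_\rho(0)=C\int_\CC|\zeta|^{2b-2}\hat P_\rho(\zeta)\,d^2\zeta=C'D_\rho(0), \]
with non-zero constants depending only on $b$.

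Lemma \ref{average} applies to the family $\alpha\circ(\Phi+\rho H)$, because $a>db\ge2b$ and because varying $H$ moves the gradient at $x$ in all directions. Together with (\ref{eq-bound}) it shows that $D_\rho(0)=O(1)$. By (\ref{eq-lower}) this is the estimate (\ref{eq-vol}).
\end{proof}

\section{Geometric applications}\label{sec-appl}

We call a variety rationally connected if a smooth projective model of it is.

\begin{corollary}\label{rc}
Let $Y\subset\PP^n$ be a smooth hypersurface of degree $d$, with $m$ and $n$ as in theorem \ref{main}. Then for every $e\ge1$ and every effective divisor $D$ of degree $de$ on $\PP^m$, the spaces $M(Y)$ and $M(Y,D)$ are non-empty and irreducible of the expected dimension. They have rational singularities and are rationally connected.
\end{corollary}

\begin{proof}
The $k$-planes in $Y$ through a given $(k-1)$-plane of $Y$ are cut out in $\PP^{n-k}$ by $\binom{d+k-1}{k}\le d^k$ equations. Hence $Y$ contains an $m$-plane, and $M(Y)$ is non-empty. The tuples without a common zero form an open cone in $V^N$. Its image under the open map $\Phi$ is a cone that contains a neighborhood of $0$. So all $M(Y,D)$ are non-empty too.

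The statements on dimension, irreducibility and singularities now follow from theorem \ref{main}. By lemma \ref{volume}, the projectivizations of $\Phi^{-1}(0)$ and of $C_G$ are complete intersections with rational, hence canonical, singularities. Their anticanonical bundles $\OO(a-db)$ and $\OO(a+1-db)$ are ample. Fano varieties with klt singularities are rationally connected \cite{Z}. These two varieties dominate $M(Y)$ and $M(Y,D)$, respectively, which proves the last claim.
\end{proof}

For $m=1$ we can let the divisor move. This gives the spaces of irreducible curves in Gathmann's theory, whose irreducibility is shown in \cite{G} section 1 when $Y$ is a hyperplane.

\begin{corollary}
Let $Y\subset\PP^n$ be smooth with $d^2\le n$, and let $\mu_1,\dots,\mu_k\ge0$ satisfy $\sum\mu_i\le de$. Consider the stack of stable maps $(\PP^1,x_1,\dots,x_k,f)$ of degree $e$ with $f(\PP^1)\not\subset Y$ and $f^*Y\ge\sum\mu_ix_i$. It is integral of dimension $e(n+1)+n-3+k-\sum\mu_i$, it has rational singularities, and its coarse space is rationally connected.
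\end{corollary}

\begin{proof}
The distinct points $x_i$ together with a divisor $D\ge\sum\mu_ix_i$ of degree $de$ form a smooth rational variety of dimension $k+de-\sum\mu_i$. By theorem \ref{main} the space of parametrized maps is flat over it, with fibers $M(Y,D)$. By corollary \ref{rc} and \cite{E} this space is integral with rational singularities. A fibration with rationally connected base and general fiber is rationally connected \cite{GHS}. It remains to divide by the automorphism group of $\PP^1$.
\end{proof}

Our last application uses the main theorem for $\PP^{m-1}$ to produce maps from $\PP^m$. This gains a factor of $d$ in the bound on $n$.

\begin{theorem}\label{surj}
Let $F$ be a nonsingular form of degree $d$ in $n+1$ variables. Assume that $n\ge d^m$, or that $m\ge3$ and $n+1=d^m$. Then every form $G$ of degree $de$ in $m+1$ variables is equal to $F(x_0,\dots,x_n)$ for some forms $x_i$ of degree $e$. If $n+1<d^m$, this is false for all large $e$.
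\end{theorem}

\begin{proof}
If $n+1<d^m$ then $a<b$ for large $e$ by remark \ref{sharp}, which proves the last statement.

Let $\Psi$ be the substitution map for forms in $s_0,\dots,s_{m-1}$. It is flat and surjective, and its fibers are integral with rational singularities. For $m\ge2$ this is theorem \ref{main}. For $m=1$ we have $\Psi=F$, whose only singular fiber is the cone over a smooth Fano hypersurface.

Substitute $s_m=ts_0$. A form in $s_0,\dots,s_m$ becomes a form in $s_0,\dots,s_{m-1}$ in which the coefficient of a monomial $s^\mu$ is an arbitrary polynomial in $t$ of degree at most $\mu_0$. So $V^N$ and $W$ are the spaces of sections of two vector bundles $\mathcal V$ and $\mathcal W$ on the projective $t$-line, both sums of line bundles $\OO(\mu_0)$. The map $\Phi$ is induced by a morphism $\mathcal V\to\mathcal W$ that is equal to $\Psi$ in both standard trivializations. Put $\delta=\deg\mathcal V-\deg\mathcal W$.

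Regard $G_0=G|_{s_m=0}$ as an element of $W$, and let $\mathcal T\subset\mathcal V$ be the preimage of this section of $\mathcal W$. Then $\mathcal T$ is a local complete intersection that is flat over $\PP^1$. By \cite{E} it has rational, hence canonical, singularities. By adjunction, $-K_{\mathcal T/\PP^1}$ has degree $\delta$ on every section of $\mathcal T$.

Let $B$ be an irreducible family of sections that dominates the fiber $T=\Psi^{-1}(G_0)$ over $t=0$. Its general members lift to a resolution of $\mathcal T$ that is an isomorphism over the smooth locus. The normal bundles of the lifts have degree at most $\delta$, because the singularities are canonical. By generic smoothness they are generated by global sections at $t=0$, so they have no $H^1$. Hence $\dim B\le\delta+\dim T$. It follows that the sections of $\mathcal T$ through a general point $v\in T$ form a set of dimension at most $\delta$.

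For such a $v$, restrict $\Phi$ to a map
\[ \{x\in V^N:x|_{s_m=0}=v\}\longrightarrow\{G'\in W:G'|_{s_m=0}=G_0\}. \]
Source and target are affine spaces of dimensions $\deg\mathcal V$ and $\deg\mathcal W$. Scaling $s_m$ acts on them with positive weights and with fixed points $v$ and $G_0$, and the map is equivariant. We have just shown that its fiber over $G_0$ has the expected dimension $\delta$. So the map is open at $v$, and by equivariance it is surjective. In particular its image contains $G$.
\end{proof}

\begin{remark}
The forms $x_i$ in theorem \ref{surj} may have common zeros. Corollary \ref{rc} concerns maps without incidence conditions; we do not prove the version for maps through given points that is part of rational simple connectedness in \cite{dJS}. Our optimality statements refer to theorems \ref{main} and \ref{surj}. Irreducibility alone is expected to hold in a larger range.
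\end{remark}

\end{document}
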